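\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\ldim}{\underline{\dim}\,}
\newcommand{\Conv}{\mathop{\mbox{\Large$\ast$}}}

\begin{document}
\title{The exact overlaps conjecture over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu$ be a self-similar measure on a non-archimedean local field $F$, with contraction ratios that do not all lie in one proper closed subfield. We prove that the dimension of $\nu$ is the minimum of $1$ and the random walk entropy divided by the Lyapunov exponent. No separation condition is imposed. In particular, the exact overlaps conjecture holds for every self-similar set and measure in $\Q_p$. The assumption on the ratios cannot be dropped in general, and we find the formula that holds without it. We also show that, for $k$ maps of $\Q_p$ with fixed distinct translations and fixed weights, the super-critical ratios for which $\nu$ is not absolutely continuous form a set of Hausdorff dimension at most $k-1$. Both results rest on a dimension theorem for random infinite convolutions.
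\end{abstract}

\maketitle

\section{Introduction and main results}

When the pieces of a self-similar set are disjoint, its dimension can be read off from the contraction ratios. When they overlap, the same number is only an upper bound. The exact overlaps conjecture says that on the real line this bound can be missed for just two reasons: it exceeds $1$, or two compositions of the maps coincide. Following the work of Hochman \cite{H} and a decade of partial results, the conjecture was proved in 2026 by OpenAI \cite{OAI} and, independently, by Kittle and Kogler \cite{KK}.

The question makes sense over every local field. Over $\Q_p$ it is a question about congruences: how many residues modulo $p^n$ are represented by expansions with given digits? The real proofs rely on the growth of entropy under convolution, or on Gaussian approximation. A non-archimedean field has small open subgroups, and in positive characteristic it has compact subgroups of every dimension in $[0,1]$, whose Haar measures gain no entropy when convolved with themselves. In this paper we settle the problem for all non-archimedean local fields. The main step is to identify, by a zero-one law, the translations under which the measure becomes invariant at small scales.

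\subsection{Dimension of self-similar measures over local fields}

Let $F$ be a non-archimedean local field, with ring of integers $\cO$, uniformizer $\varpi$, residue field of size $q$, and valuation $v$ normalized by $v(\varpi)=1$. For $x\in F^d$ put $v(x)=\min_i v(x_i)$ and $|x|=q^{-v(x)}$. In this metric $F^d$ has Hausdorff dimension $d$. Logarithms and entropies are taken in base $q$.

Consider the maps
\begin{equation}\label{eq:ifs}
g_i(x)=\lam_i x+t_i,\qquad \lam_i\in F,\quad 0<|\lam_i|<1,\quad t_i\in F^d,\qquad i=1,\dots,k,
\end{equation}
and a probability vector $\bw=(w_1,\dots,w_k)$ with positive entries. The \emph{attractor} is the non-empty compact set $K=\bigcup_i g_i(K)$, and the \emph{self-similar measure} is the probability measure $\nu=\sum_i w_i\,g_i\nu$. For a word $u=u_1\dots u_n$ write $g_u=g_{u_1}\circ\dots\circ g_{u_n}$. The system has \emph{exact overlaps} if $g_u=g_{u'}$ for two different words. With $\mu=\sum_i w_i\delta_{g_i}$, the Lyapunov exponent and the random walk entropy are
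\[
\chi(\mu)=\sum_i w_i\,v(\lam_i),\qquad h(\mu)=\lim_{n\to\infty}\frac{H(\mu^{*n})}{n}=\inf_n \frac{H(\mu^{*n})}{n}.
\]
If there are no exact overlaps, then $h(\mu)=H(\bw)$.

We say that a family of elements \emph{generates} $F$ if no proper closed subfield contains all of them. This is automatic for $F=\Q_p$. For $F=\FF_p((\varpi))$ it holds as soon as one of the elements has valuation $1$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $d=1$ and suppose that $\lam_1,\dots,\lam_k$ generate $F$. Then $\nu$ is exact dimensional and
\[
\dim\nu=\min\left\{1,\ \frac{h(\mu)}{\chi(\mu)}\right\}.
\]
If there are no exact overlaps, then $\dim_H K=\min\{1,s\}$, where $\sum_i|\lam_i|^s=1$.
\end{thm}

For example, the set $\{\sum_{n\ge0}a_n3^n: a_n\in\{0,1,t\}\}\subset\Z_3$ has dimension $1$ for every irrational $t\in\Z_3$, however well $t$ is approximated by rationals. Hence it meets $3^{n-o(n)}$ residue classes modulo $3^n$. This is the $3$-adic form of Furstenberg's conjecture on projections of the one-dimensional Sierpi\'nski gasket, whose real form was proved in \cite{H}.

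Some assumption on the ratios is needed. In $F=\FF_2((\varpi))$ take the maps $\varpi^2x+t$ with $t\in\{0,1,\tau\}$, where $\tau\in\FF_2((\varpi^2))$ is not a rational function. There are no exact overlaps and $s=\frac12\log_23>\frac12$. However, $K$ lies in the subfield $\FF_2((\varpi^2))$, which has dimension $\frac12$.

The next theorem accounts for all examples of this kind. Given a linear subspace $V\le F^d$, each $g_i$ induces a map of $F^d/V$. Let $\mu_V$ be the corresponding image of $\mu$.

\begin{thm}\label{thm:general}
Let $d\ge1$ and suppose that $\lam_1,\dots,\lam_k$ generate $F$. Then $\nu$ is exact dimensional and
\[
\dim\nu=\inf_{V\le F^d}\left(\dim V+\frac{h(\mu_V)}{\chi(\mu)}\right).
\]
\end{thm}

\begin{rem}
This gives the dimension of \emph{every} self-similar measure on $F$. Let $F_0$ be the closed subfield generated by the ratios. It is a local field, and $F\cong F_0^d$ with $d=[F:F_0]<\infty$. The norm on $F_0^d$ is equivalent to $|\cdot|^{1/d}$. Theorem \ref{thm:general} over $F_0$ therefore yields
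\[
\dim\nu=\inf_V\left(\frac{\dim_{F_0}V}{[F:F_0]}+\frac{h(\mu_V)}{\chi(\mu)}\right),
\]
where $V$ runs over the $F_0$-subspaces of $F$.
\end{rem}

\subsection{Absolute continuity}

In the \emph{super-critical} region $H(\bw)>\chi(\mu)$ one expects more than full dimension. For $\Q_p$ we prove the following.

\begin{thm}\label{thm:ac}
Fix $k\ge2$, distinct $t_1,\dots,t_k\in\Q_p$ and a probability vector $\bw$ with positive entries. The set of $(\lam_1,\dots,\lam_k)\in(p\Z_p\setminus\{0\})^k$ such that $H(\bw)>\chi(\mu)$ and $\nu$ is not absolutely continuous with respect to Haar measure has Hausdorff dimension at most $k-1$.
\end{thm}

The bound can be attained. Take $p=2$, $(t_1,t_2,t_3)=(1,5,0)$ and $\bw=(0.495,0.495,0.01)$, and let all ratios have valuation $1$. Then $\chi(\mu)=1$ and $1<H(\bw)<1.1$. On the surface $\lam_2=5\lam_1-4$ the maps $g_1$ and $g_2$ commute. There we have $h(\mu)\le\frac12H(\mu^{*2})\le H(\bw)-w_1w_2<1$, so $\nu$ is singular.

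\subsection{Background}

The exact overlaps conjecture goes back to Simon; see the survey \cite{Vsurvey} for its history. Hochman proved it under exponential separation, by means of an inverse theorem for the entropy of convolutions \cite{H}. In $\mathbb R^d$ he found a second cause of dimension drop, namely saturation on an invariant subspace \cite{HRd}. The subspaces in Theorem \ref{thm:general} play the same role. The separation condition was removed by Varj\'u for Bernoulli convolutions \cite{V}, by Rapaport for algebraic ratios \cite{R1}, and finally in \cite{OAI,KK} for all systems on the line. The material accompanying \cite{KK} treats $\mathbb R^d$ when the rotations generate a virtually solvable group, and Rapaport \cite{R2} has extended the argument of \cite{OAI} to diagonal self-affine sets.

For absolute continuity, Shmerkin \cite{Sh} observed that a measure of full dimension becomes absolutely continuous after convolution with a measure of power Fourier decay. For typical Bernoulli convolutions such decay is supplied by an argument of Erd\H os and Kahane \cite{Er,Ka}. A non-homogeneous self-similar measure need not be a convolution, but Galicer, Saglietti, Shmerkin and Yavicoli \cite{GSSY} wrote it as an average of random infinite convolutions. This led to absolute continuity for almost all super-critical ratios, on the line by Saglietti, Shmerkin and Solomyak \cite{SSS} and in the plane by Solomyak and \'Spiewak \cite{SS}. Theorem \ref{thm:ac} is the $p$-adic counterpart of these two results, with a bound on the dimension of the exceptional set.

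Much less has been done over non-archimedean fields. Abram and Lagarias \cite{AL} and Hare and V\'avra \cite{HV} studied $p$-adic fractals, including self-similar ones with overlaps, that are described by finite automata. We are not aware of an earlier version of Theorem \ref{thm:main}, even under exponential separation.

\subsection{Strategy of the proof}

As in \cite{GSSY,SSS}, we cut the coding sequence into long blocks and condition on the number of times each letter occurs in each block. This fixes the linear parts at a negligible cost in entropy, and leaves a sum of independent random variables.

Suppose that the dimension is smaller than the entropy predicts. Then a sum of $n$ consecutive terms has entropy of order $n$ at scales finer than its last term. Nothing is known about where these scales lie. Here we use two ideas from \cite{OAI,KK}; see also the exposition in \cite{R2}. The first is that, since iterated sumsets of the digits are small, this entropy must come from two-point measures of total mass of order $n$. Lemma \ref{lem:branch} is an ultrametric version of \cite[Lemma 3.2]{OAI} and \cite[Theorem 1.3]{KK}. The second is that, for rapidly increasing values of $n$, the two-point measures reaching a given scale come from disjoint groups of terms, and so are independent.

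From this point our argument is different. We consider the group of translations under which the contribution of the remote past becomes asymptotically invariant. Permuting finitely many blocks does not change this group, because the ratios commute. By the Hewitt--Savage law it is therefore not random. It is then invariant under each ratio separately, which forces it to be a linear subspace. The two-point measures show that this subspace is not zero, and we pass to the quotient and use induction. No inverse theorem is needed, and the proof is the same in all characteristics.

Theorem \ref{thm:ac} follows the scheme of \cite{Sh,SSS,SS}. We split the random convolution into a factor of full dimension and a sparse factor, and prove Fourier decay for the latter by a $p$-adic form of the Erd\H os--Kahane argument. This last step uses the density of $\Z$ in $\Z_p$, and we make no claim about absolute continuity over other fields.

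\subsection{Random self-similar measures}

A \emph{model} $\Sigma$ on $F^d$ consists of a finite set $I$, a fully supported Bernoulli measure $\PP$ on $\Omega=I^{\mathbb N}$, and, for each $i\in I$, a ratio $\lam_i\in F$ with $0<|\lam_i|<1$ and a finitely supported probability measure $\theta_i$ on $F^d$. We write $T$ for the shift on $\Omega$ and $\E$ for integration against $\PP$. For $a\in F\setminus\{0\}$, the image of a measure $\theta$ under $x\mapsto ax$ is denoted by $a\cdot\theta$. Put
\[
\Lam_n=\Lam_n(\om)=\lam_{\om_1}\cdots\lam_{\om_n},\qquad S_n=v(\Lam_n),
\]
with $\Lam_0=1$, and
\[
\eta_n^\om=\Conv_{j=1}^n\Lam_{j-1}\cdot\theta_{\om_j},\qquad
\eta^\om=\Conv_{j=1}^\infty\Lam_{j-1}\cdot\theta_{\om_j}.
\]
Then
\begin{equation}\label{eq:ss}
\eta^\om=\eta_n^\om*\bigl(\Lam_n\cdot\eta^{T^n\om}\bigr).
\end{equation}
The Lyapunov exponent and the entropy of the model are
\[
\chi(\Sigma)=\E S_1,\qquad h(\Sigma)=\lim_{n\to\infty}\frac{\E H(\eta_n^\om)}n=\inf_n\frac{\E H(\eta_n^\om)}n,
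\]
where the limit exists by subadditivity. For $V\le F^d$, projecting the measures $\theta_i$ gives a model $\Sigma_V$ on $F^d/V$.

Let $\ldim\rho$ be the essential infimum of the lower local dimension of a measure $\rho$. Equivalently, it is the infimum of the Hausdorff dimensions of Borel sets of positive measure.

\begin{thm}\label{thm:model}
Let $\Sigma$ be a model on $F^d$ whose ratios generate $F$. There is a subspace $V\le F^d$ such that, for $\PP$-a.e.\ $\om$,
\[
\ldim\eta^\om\ge\dim V+\frac{h(\Sigma_V)}{\chi(\Sigma)}.
\]
\end{thm}

\section{Preliminaries}

Multiplying all translations by a power of $\varpi$, we may assume that they lie in $\cO^d$. Then $\nu$ and all the measures $\eta^\om$ are supported on $\cO^d$. For $V\le F^d$, the module $V\cap\cO^d$ is a direct summand of $\cO^d$. We use a basis of a complement to identify $F^d/V$ with $F^{d-\dim V}$. The case $d=0$ is allowed.

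\subsection{Entropy and total variation}

For $R\in\Z$ let $\cD_R$ be the partition of $F^d$ into cosets of $\varpi^R\cO^d$, and let $\cD_R(x)$ be the cell containing $x$. Each cell of $\cD_R$ has $q^d$ \emph{children} in $\cD_{R+1}$.

For $R\le R'$, the conditional entropy $H(\rho,\cD_{R'}|\cD_R)$ is at most $d(R'-R)$. It is concave in $\rho$ and does not change when $\rho$ is translated. Hence
\begin{equation}\label{eq:conv}
H(\rho*\rho',\cD_{R'}|\cD_R)\ge H(\rho',\cD_{R'}|\cD_R).
\end{equation}
Also $H(a\cdot\rho,\cD_{R+v(a)})=H(\rho,\cD_R)$.

For a signed measure $\sigma$ put $\|\sigma\|_R=\frac12\sum_{D\in\cD_R}|\sigma(D)|$. This seminorm does not increase under convolution with a probability measure. If $\rho,\rho'$ are probability measures, $R\ge0$ and $\|\rho-\rho'\|_R=\eps$, then
\begin{equation}\label{eq:cont}
\bigl|H(\rho,\cD_R|\cD_0)-H(\rho',\cD_R|\cD_0)\bigr|\le dR\eps+H(\eps,1-\eps).
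\end{equation}
Indeed, as measures on $\cD_R$, both are of the form $(1-\eps)\sigma+\eps\sigma'$ with a common probability measure $\sigma$. So both entropies exceed $(1-\eps)H(\sigma,\cD_R|\cD_0)$ by an amount between $0$ and the right-hand side of \eqref{eq:cont}.

\subsection{Entropy dimension of a model}

Put $a_n(\Sigma)=\E H(\eta^\om,\cD_{S_n})$. By \eqref{eq:ss}, the measures $\eta^\om$ and $\eta_n^\om$ agree on $\cD_{S_n}$. The proof of the next lemma uses the local entropy averages of Hochman and Shmerkin \cite{HS}.

\begin{lem}\label{lem:alpha}
The limit $\alpha(\Sigma)=\lim_n a_n(\Sigma)/(n\chi(\Sigma))$ exists and equals the supremum of the sequence. Moreover, $\ldim\eta^\om\ge\alpha(\Sigma)$ for $\PP$-a.e.\ $\om$.
\end{lem}

\begin{proof}
Let $f_m(\om)=H(\eta^\om,\cD_{S_m})$, which depends only on $\om_1,\dots,\om_m$. By \eqref{eq:ss}, $\eta^\om$ is an average of translates of $\Lam_n\cdot\eta^{T^n\om}$, each supported on a single cell of $\cD_{S_n}$. So the conditional measure $\eta^\om_D$ on a cell $D\in\cD_{S_n}$ of positive mass is also an average of such translates. By concavity,
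\begin{equation}\label{eq:comp}
H(\eta_D^\om,\cD_{S_{n+m}})\ge f_m(T^n\om).
\end{equation}
Averaging gives $a_{n+m}\ge a_n+a_m$, which proves the first claim.

Now fix $m$ and $\om$, and let $x$ have law $\eta^\om$. The variables
\[
\iota_l=-\log\frac{\eta^\om(\cD_{S_{(l+1)m}}(x))}{\eta^\om(\cD_{S_{lm}}(x))},\qquad l\ge0,
\]
have uniformly bounded second moments, since each cell is split into a bounded number of pieces. By \eqref{eq:comp}, the conditional expectation of $\iota_l$ given $\cD_{S_{lm}}$ is at least $f_m(T^{lm}\om)$. Apply the strong law for martingale differences in $x$, and the ordinary strong law in $\om$. For a.e.\ $\om$ and $\eta^\om$-a.e.\ $x$ this gives
\[
\liminf_{l\to\infty}\frac{-\log\eta^\om(\cD_{S_{lm}}(x))}{S_{lm}}\ge\frac{a_m}{m\chi(\Sigma)}.
\]
The sequence $(S_{lm})_l$ has bounded gaps, so the left-hand side is the lower local dimension at $x$. Finally let $m\to\infty$.
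\end{proof}

\subsection{Branching}

The \emph{branching mass} of a probability measure $\rho$ at level $R$ is the mass lying outside the heaviest children:
\[
b_R(\rho)=\sum_{D\in\cD_R}\Bigl(\rho(D)-\max_{D'\in\cD_{R+1},\,D'\subset D}\rho(D')\Bigr)\in[0,1].
\]
It satisfies $b_{R+v(a)}(a\cdot\rho)=b_R(\rho)$. It plays the role of the Bernoulli content in \cite{R2}.

\begin{lem}\label{lem:branch}
Let $\rho$ be a finitely supported probability measure on $F^d$, let $L\in\Z$ and let $N\ge1$. Then
\[
N\bigl(H(\rho)-H(\rho,\cD_L)\bigr)-H(\rho^{*N})\le N(Nd+2)\sum_{R\ge L}b_R(\rho).
\]
\end{lem}

\begin{proof}
Let $X_1,\dots,X_N$ be independent with law $\rho$. Let $Z$ be their sum, and put $\mathbf X_R=(\cD_R(X_i))_{i\le N}$. The left-hand side is at most
\[
H(X_1,\dots,X_N\mid\mathbf X_L,Z)=\sum_{R\ge L}H(\mathbf X_{R+1}\mid\mathbf X_R,Z).
\]
Fix $R$ and condition on $\mathbf X_R=(D_1,\dots,D_N)$. The $X_i$ remain independent. Let $D_i'$ be a heaviest child of $D_i$, and let $c$ be the sum of the conditional probabilities of the events $X_i\notin D_i'$. Let $A$ be the union of these events, and let $A'$ be the event $Z\notin D_1'+\dots+D_N'$.

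Then $A'\subset A$. On $A\setminus A'$ at least two of the events $X_i\notin D_i'$ occur, so $A\setminus A'$ has probability at most $c^2$. Since $A'$ is determined by $Z$ and $H(x,1-x)\le2\sqrt x$, we get $H(\one_A\mid Z)\le2c$. The tuple $\mathbf X_{R+1}$ is constant off $A$ and takes at most $q^{Nd}$ values, so $H(\mathbf X_{R+1}\mid\one_A)\le Ndc$. Together these give $H(\mathbf X_{R+1}\mid Z)\le(Nd+2)c$. The average of $c$ over $(D_1,\dots,D_N)$ is $Nb_R(\rho)$, and the lemma follows.
\end{proof}

The next lemma turns branching into invariance. Its proof is Mineka's coupling \cite{Mi}.

\begin{lem}\label{lem:mineka}
Let $R_0<R$, and let $\sigma_1,\sigma_2,\dots$ be probability measures on $F^d$ with $\sum_lb_{R_0}(\sigma_l)=\infty$. Then there is $y\in F^d$ with $v(y)=R_0$ such that, for every $l_0$,
\[
\lim_{l\to\infty}\|\sigma_{l_0}*\dots*\sigma_l*(\delta_y-\delta_0)\|_R=0.
\]
\end{lem}

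\begin{proof}
We work in the discrete group $F^d/\varpi^R\cO^d$. Let $Y$ be the finite set of classes of valuation $R_0$. For $y\in Y$ put $m_{l,y}(x)=\min\{\sigma_l(x),\sigma_l(x+y)\}$, and let $|m_{l,y}|$ be the total mass.

In each cell $D\in\cD_{R_0}$ choose a class $x_D$ of maximal $\sigma_l$-mass. The part of $D$ outside the child containing $x_D$ is $x_D+Y$, and its mass is $\sum_{y\in Y}m_{l,y}(x_D)$. Hence $b_{R_0}(\sigma_l)\le\sum_{y\in Y}|m_{l,y}|$. So we can fix $y\in Y$ with $\sum_l|m_{l,y}|=\infty$.

Let $\beta=\frac12(\delta_0+\delta_y)$. Then $\sigma_l\ge m_{l,y}*\beta$. Expanding the convolution, we see that $\sigma_{l_0}*\dots*\sigma_l$ is a mixture of probability measures of the form $\sigma*\beta^{*N}$. Here $N$ is distributed as a sum of independent $\{0,1\}$-valued variables with means $|m_{l_0,y}|,\dots,|m_{l,y}|$, so $N\to\infty$ in probability. It remains to note that
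\[
\|\beta^{*N}*(\delta_y-\delta_0)\|_R\le2^{-N}\binom N{\lfloor N/2\rfloor}\longrightarrow0\quad\text{as }N\to\infty.\qedhere
\]
\end{proof}

\subsection{Closed subrings}

\begin{lem}\label{lem:ring}
Let $A$ be a closed subring of $F$ containing $\lam$ and $\lam^{-1}$, where $0<|\lam|<1$. Then $A$ is a field.
\end{lem}

\begin{proof}
In characteristic $p$, the ring $A$ contains $\FF_p((\lam))$. If $F$ is an extension of $\Q_p$, then $A\supset\Z_p$, and the non-leading coefficients of the minimal polynomial of $\lam$ over $\Q_p$ lie in $p\Z_p$. So a power of $\lam$ lies in $pA$, whence $p^{-1}\in A$ and $A\supset\Q_p$. In both cases $A$ contains a field over which $F$ has finite degree. An integral domain of finite dimension over a field is a field.
\end{proof}

\section{Finding a saturated subspace}

Throughout this section $\Sigma$ is a model whose ratios generate $F$. We write $\alpha,\chi,h,a_n$ for the quantities attached to it.

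Seen from the scale $|\Lam_n|$, the first $n$ factors of $\eta^\om$ are expanded rather than contracted. To describe them, put
\[
\rho_{j,n}^\om=\Conv_{i=j+1}^{j+n}\Lam_i^{-1}\cdot\theta_{\om_i},\qquad\rho_n^\om=\rho_{0,n}^\om.
\]
Then $\rho_n^\om$ depends only on $\om_1,\dots,\om_n$, and
\begin{equation}\label{eq:rev}
\rho_{j,n}^\om=\Lam_j^{-1}\cdot\rho_n^{T^j\om},\qquad\Lam_n^{-1}\cdot\eta_n^\om=\rho_n^{(\om_n,\dots,\om_1)}.
\end{equation}

\subsection{The invariance group of the remote past}

For $R\in\Z$ define
\[
G_R(\om)=\Bigl\{y\in F^d:\ \lim_{n\to\infty}\|\rho_{j,n}^\om*(\delta_y-\delta_0)\|_R=0\ \text{ for every }j\ge0\Bigr\}.
\]
This is a subgroup of $F^d$ containing $\varpi^R\cO^d$, so it is open and closed. It decreases as $R$ increases.

\begin{prop}\label{prop:V}
There are subgroups $G_R$, $R\in\Z$, such that $G_R(\om)=G_R$ for all $R$ and $\PP$-a.e.\ $\om$. Their intersection $V_\Sigma=\bigcap_RG_R$ is an $F$-linear subspace.
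\end{prop}

\begin{proof}
Since $\rho^\om_{j+1,n}$ is a convolution factor of $\rho^\om_{j,n+1}$, the defining condition for $j+1$ implies the one for $j$. So finitely many values of $j$ may be omitted from the definition. By \eqref{eq:rev} this gives, for every $n$,
\begin{equation}\label{eq:equiv}
G_R(\om)=\Lam_n^{-1}\,G_{R+S_n}(T^n\om).
\end{equation}
The right-hand side does not change when $\om_1,\dots,\om_n$ are permuted. By the Hewitt--Savage zero-one law \cite{HeS}, each of the Borel events $\{\om:y\in G_R(\om)\}$ has probability $0$ or $1$. This event depends only on $R$ and on the class of $y$ modulo $\varpi^R\cO^d$, so there are only countably many of them. This proves the first claim.

Every letter has positive probability, so \eqref{eq:equiv} with $n=1$ gives $\lam_iG_R=G_{R+v(\lam_i)}$ for all $i\in I$. Hence $\lam_iV_\Sigma=V_\Sigma$. As $V_\Sigma$ is a closed subgroup, $\{a\in F:aV_\Sigma\subset V_\Sigma\}$ is a closed subring containing every $\lam_i^{\pm1}$. It is a field by Lemma \ref{lem:ring}, and so it equals $F$.
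\end{proof}

\subsection{Saturation}

The subspace $V_\Sigma$ contributes its full dimension to $\alpha$.

\begin{prop}\label{prop:sat}
For $V=V_\Sigma$ we have $\alpha(\Sigma)\ge\dim V+\alpha(\Sigma_V)$.
\end{prop}

\begin{proof}
Fix $m$. Rescale \eqref{eq:ss} by $\Lam_n^{-1}$ and use \eqref{eq:rev}. The word $(\om_n,\dots,\om_1)$ has the same law as $(\om_1,\dots,\om_n)$ and is independent of $T^n\om$. Therefore
\[
a_{n+m}-a_n=\iint H\bigl(\rho_n^{\om'}*\eta^\om,\ \cD_{S_m(\om)}\big|\cD_0\bigr)\,d\PP(\om')\,d\PP(\om).
\]
Let $\mathfrak m$ be the Haar probability measure on $V\cap\cO^d$. Modulo $\varpi^R\cO^d$ it is a finite average of point masses $\delta_y$ with $y\in V$. Hence $\|\rho_n^{\om'}-\rho_n^{\om'}*\mathfrak m\|_R\to0$ for every $R$ and a.e.\ $\om'$. By \eqref{eq:cont}, \eqref{eq:conv} and Fatou's lemma,
\[
\liminf_{n\to\infty}(a_{n+m}-a_n)\ge\E H(\mathfrak m*\eta^\om,\cD_{S_m})=m\chi\dim V+a_m(\Sigma_V).
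\]
The equality holds because, in coordinates adapted to $V$, the measure $\mathfrak m*\eta^\om$ is the product of $\mathfrak m$ and the projection of $\eta^\om$ to $F^d/V$. Averaging over $n=m,2m,3m,\dots$ shows that $m\chi\alpha$ is at least the right-hand side. Divide by $m\chi$ and let $m\to\infty$.
\end{proof}

\subsection{Dimension drop makes the subspace non-trivial}

\begin{prop}\label{prop:nonzero}
If $\alpha\chi<h$, then $V_\Sigma\ne\{0\}$.
\end{prop}

\begin{proof}
\emph{Step 1: branching at fine scales.} Write $h-\alpha\chi=(d+2)\delta$ and $L_n=\lfloor\delta n\rfloor$. By \eqref{eq:rev} and Lemma \ref{lem:alpha}, we have $\E H(\rho_n^\om)\ge nh$ and $\E H(\rho_n^\om,\cD_0)=a_n\le n\alpha\chi$. Hence
\[
\E\bigl[H(\rho_n^\om)-H(\rho_n^\om,\cD_{L_n})\bigr]\ge nh-n\alpha\chi-dL_n\ge2\delta n.
\]
Suppose that each $\theta_i$ has at most $k_0$ atoms. Then $(\rho_n^\om)^{*N}$ has at most $(N+1)^{k_0n}$ atoms. Fix $N$ with $k_0\log(N+1)\le\delta N$. Lemma \ref{lem:branch} gives, for every $n$,
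\[
\Gamma_n:=\sum_{R\ge L_n}\E\,b_R(\rho_n^\om)\ge cn,\qquad c=\frac\delta{Nd+2}.
\]
For a given $n$ there are only finitely many measures $\rho_n^\om$, and they are finitely supported. So there is $L_n'$ such that $b_R(\rho_n^\om)=0$ for all $R>L_n'$ and all $\om$. We have no bound on $L_n'$, and need none.

\emph{Step 2: bringing the branching to a fixed scale.} Let $\ell=\max_iv(\lam_i)$. Fix $n$, and for $j\ge0$ put
\[
\gamma_j=\sum_{\substack{S_j\le R<S_j+\ell\\R\ge L_n}}b_R\bigl(\rho_n^{T^j\om}\bigr),\qquad W_n=\sum_{j\ge0}\gamma_j.
\]
By \eqref{eq:rev},
\begin{equation}\label{eq:gamma}
\gamma_j\le\sum_{R=0}^{\ell-1}b_R(\rho_{j,n}^\om)\le\ell.
\end{equation}
Let $\bar\gamma_j=\E[\gamma_j\mid\om_1,\dots,\om_j]$. It is given by the same sum as $\gamma_j$, with each term replaced by the constant $\E\,b_R(\rho_n^\om)$. The increments of $(S_j)$ lie in $[1,\ell]$, so every $R\ge0$ belongs to at least one and at most $\ell$ of the intervals $[S_j,S_j+\ell)$. Thus, for every $\om$,
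\[
\Gamma_n\le\sum_j\bar\gamma_j\le\ell\,\Gamma_n.
\]
In particular $\E W_n\ge\Gamma_n$. Since $\gamma_j$ depends only on $\om_1,\dots,\om_{j+n}$, we also have
\[
\E W_n^2\le2\sum_j\E\Bigl[\gamma_j\Bigl(\sum_{j\le j'<j+n}\gamma_{j'}+\sum_{j'\ge j+n}\bar\gamma_{j'}\Bigr)\Bigr]\le2\ell(n+\Gamma_n)\,\E W_n.
\]
The Paley--Zygmund inequality now gives
\begin{equation}\label{eq:PZ}
\PP\bigl(W_n\ge cn/2\bigr)\ge\frac{\Gamma_n}{8\ell(n+\Gamma_n)}\ge\frac c{8\ell(1+c)}.
\end{equation}
On this event, the sum of $\gamma_j$ over some residue class of $j$ modulo $n$ is at least $c/2$. The intervals $(j,j+n]$ with $j$ in one residue class are disjoint.

\emph{Step 3: infinitely many lengths.} If $\gamma_j>0$, then $L_n/\ell-1<j\le L_n'$. Choose $n_1<n_2<\cdots$ growing so fast that the ranges $(L_{n_i}/\ell-1,\ L'_{n_i}+n_i]$ are disjoint. By \eqref{eq:PZ}, with positive probability $W_{n_i}\ge cn_i/2$ for infinitely many $i$. Fix such an $\om$ which also satisfies $G_R(\om)=G_R$ for all $R$.

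By Step 2 and \eqref{eq:gamma}, there are a level $R_0\in[0,\ell)$ and disjoint finite intervals $J_1<J_2<\cdots$ of positive integers such that
\[
\sum_lb_{R_0}(\sigma_l)=\infty,\qquad\text{where }\ \sigma_l=\Conv_{i\in J_l}\Lam_i^{-1}\cdot\theta_{\om_i}.
\]
Let $R>R_0$, and take $y$ from Lemma \ref{lem:mineka}. Given $j$, choose $l_0$ with $\min J_{l_0}>j$. For each $l\ge l_0$, the measure $\sigma_{l_0}*\dots*\sigma_l$ is a convolution factor of $\rho_{j,n}^\om$ once $n$ is large. Hence $y\in G_R(\om)=G_R$.

The compact sets $G_R\cap\{y:v(y)=R_0\}$, $R>R_0$, are therefore non-empty. They decrease, so they have a common point. This point is a non-zero element of $V_\Sigma$.
\end{proof}

\section{Proof of the dimension theorems}

\begin{proof}[Proof of Theorem \ref{thm:model}]
By Lemma \ref{lem:alpha}, it suffices to find $V$ with $\alpha(\Sigma)\ge\dim V+h(\Sigma_V)/\chi(\Sigma)$. We use induction on $d$, the case $d=0$ being trivial. If $\alpha(\Sigma)\chi(\Sigma)\ge h(\Sigma)$, take $V=\{0\}$.

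Otherwise $V_1=V_\Sigma$ is a non-zero subspace, by Propositions \ref{prop:V} and \ref{prop:nonzero}. The induction hypothesis, applied to $\Sigma_{V_1}$, gives $V\supset V_1$ with
\[
\alpha(\Sigma_{V_1})\ge\dim(V/V_1)+h(\Sigma_V)/\chi(\Sigma).
\]
Now add $\dim V_1$ to both sides and apply Proposition \ref{prop:sat}.
\end{proof}

We next attach a model $\Sigma^{(r)}$ to the system \eqref{eq:ifs} and an integer $r\ge3$. The construction is that of \cite{GSSY,SSS}, except that we use two block lengths. This is needed because products of exactly $r$ ratios may fail to generate $F$.

The \emph{type} of a word over $\{1,\dots,k\}$ is the vector $\mathbf n=(n_1,\dots,n_k)$ counting the occurrences of each letter. Let $I$ be the set of types of words of length $r$ or $r+1$, so that $|I|\le(r+2)^k$. For $\mathbf n\in I$ let $\lam_{\mathbf n}=\prod_i\lam_i^{n_i}$, and let $\theta_{\mathbf n}$ be the law of $g_u(0)$ for a uniformly chosen word $u$ of type $\mathbf n$.

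Take independent letters $u_1,u_2,\dots$ with law $\bw$. Cut them into consecutive blocks whose lengths are chosen from $\{r,r+1\}$ by independent fair coin tosses. Let $\om_n$ be the type of the $n$-th block. The law $\PP$ of $\om$ is a fully supported Bernoulli measure, and it depends only on $\bw$ and $r$. Given $\om$, the blocks are independent, and each is uniform among the words of its type. So the conditional law of $X=\lim_n g_{u_1\dots u_n}(0)$ is $\eta^\om$, and
\begin{equation}\label{eq:dis}
\nu=\int\eta^\om\,d\PP(\om),\qquad\chi(\Sigma^{(r)})=\bigl(r+\tfrac12\bigr)\chi(\mu).
\end{equation}
Each original ratio $\lam_i=\lam_i^{r+1}/\lam_i^r$ is a quotient of two ratios of the model. Thus both families generate the same closed subfield.

\begin{proof}[Proof of Theorem \ref{thm:general}]
\emph{Lower bound.} Fix $V\le F^d$. Let $N\ge rn$ be the total length of the first $n$ blocks, and let $\bar g$ be the map of $F^d/V$ induced by $g_{u_1\dots u_N}$. Since $N$ is independent of the letters,
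\[
H(\bar g\mid\om_1,\dots,\om_n)\ge H(\bar g\mid N)-n\log|I|\ge rn\,h(\mu_V)-nk\log(r+2).
\]
Given $\om_1,\dots,\om_n$, the map $\bar g$ is determined by $\bar g(0)$. Hence
\[
h\bigl(\Sigma^{(r)}_V\bigr)\ge r\,h(\mu_V)-k\log(r+2).
\]
As $h(\mu_V)\le\log k$, it follows that
\[
\frac{h(\Sigma^{(r)}_V)}{\chi(\Sigma^{(r)})}\ge\frac{h(\mu_V)}{\chi(\mu)}-\eps_r,
\]
where $\eps_r\to0$ does not depend on $V$.

Let $\beta$ be the infimum in the theorem. By Theorem \ref{thm:model}, almost every $\eta^\om$ vanishes on all Borel sets of Hausdorff dimension less than $\beta-\eps_r$. By \eqref{eq:dis}, so does $\nu$. Letting $r\to\infty$ gives $\ldim\nu\ge\beta$.

\emph{Upper bound.} Fix $V$, $m\ge1$ and $0<\eps<1$. Put $H_m=H(\mu_V^{*m})$ and $R_n=\lfloor n(m\chi(\mu)-\eps)\rfloor$. Apply the law of large numbers to consecutive groups of $m$ letters. Almost surely, for all large $n$, the ratio of $g_{u_1\dots u_{nm}}$ has valuation at least $R_n$, and the induced map of $F^d/V$ belongs to a deterministic set of at most $q^{n(H_m+\eps)}$ maps. Then $\cD_{R_n}(X)$ belongs to a deterministic family $\mathcal C_n$ with
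\[
|\mathcal C_n|\le q^{n(H_m+\eps)+R_n\dim V}.
\]
The cells of $\mathcal C_n$ of mass less than $n^{-2}/|\mathcal C_n|$ have total mass at most $n^{-2}$. By the Borel--Cantelli lemma, $\nu(\cD_{R_n}(X))\ge n^{-2}/|\mathcal C_n|$ for all large $n$. So the upper local dimension of $\nu$ is almost everywhere at most $\dim V+(H_m+\eps)/(m\chi(\mu)-\eps)$. Let $m\to\infty$, and let $V$ run through a sequence approaching the infimum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $d=1$ the only subspaces are $\{0\}$ and $F$, which gives the formula for $\dim\nu$. If there are no exact overlaps, take $w_i=|\lam_i|^s$. Then $h(\mu)=s\chi(\mu)$, so $\dim_HK\ge\min\{1,s\}$. The reverse inequality follows by covering $K$ with the sets $g_u(K)$.
\end{proof}

\section{Fourier decay}

From now on $F=\Q_p$ and $d=1$, and $t_1,\dots,t_k$ and $\bw$ are as in Theorem \ref{thm:ac}. Let $\psi$ be the standard additive character of $\Q_p$, whose kernel is $\Z_p$, and put $\widehat\rho(\xi)=\int\psi(\xi x)\,d\rho(x)$. We say that $\rho$ has \emph{power decay} if $|\widehat\rho(\xi)|=O(|\xi|^{-\kappa})$ for some $\kappa>0$.

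Fix positive integers $v_1,\dots,v_k$, and let $\lam=(\lam_1,\dots,\lam_k)$ range over $U=\prod_ip^{v_i}\Z_p^\times$. Fix $r\ge3$ and $M\ge2$, and consider the model $\Sigma^{(r)}$. Neither $\PP$ nor the numbers $S_n$ depend on $\lam\in U$. Write $\eta^\om=\eta'^{\om}*\eta''^{\om}$, where
\[
\eta'^{\om}=\Conv_{M\mid n}\Lam_{n-1}\cdot\theta_{\om_n},\qquad\eta''^{\om}=\Conv_{M\nmid n}\Lam_{n-1}\cdot\theta_{\om_n}.
\]
Finally, let $\Delta=\Delta(\lam)=g_{12}(0)-g_{21}(0)$.

\begin{prop}\label{prop:decay}
For every $\eps>0$ there is a set $E\subset U$ with $\dim_HE\le k-1+5\eps$ and the following property. If $\lam\in U\setminus E$ and $\Delta(\lam)\ne0$, then $\eta'^{\om}$ has power decay for $\PP$-a.e.\ $\om$.
\end{prop}

\begin{proof}
\emph{Step 1: the factors that we use.} Call a type \emph{rich} if it contains the letter $1$ at least twice and the letter $2$ at least once. The words of a rich type $\mathbf n$ include a pair $12u$, $21u$ and a pair $112u'$, $121u'$. The corresponding translations differ by $\Delta$ and by $\lam_1\Delta$, respectively. Each word has weight at least $k^{-r-1}$, and $|1+z|\le2-\frac14|1-z|^2$ on the complex unit circle. Hence
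\begin{equation}\label{eq:factor}
|\widehat{\theta_{\mathbf n}}(\zeta)|\le1-\tfrac14k^{-r-1}\max\bigl\{|\psi(\zeta\Delta)-1|,\ |\psi(\zeta\lam_1\Delta)-1|\bigr\}^2.
\end{equation}

Let $n_1<n_2<\cdots$ be the multiples $n$ of $M$ for which $\om_n$ is rich. Almost surely there are infinitely many. Put $m_l=S_{n_l-1}$, so that $m_l\ge l$. The gaps $\tau_l=m_{l+1}-m_l$ are independent, identically distributed and integrable. Choose an integer $D>v_1$ with $\E[\tau_1\one_{\tau_1>D-v_1}]<\eps$. Then choose $\delta>0$ so small that
\[
D\delta\le\eps\qquad\text{and}\qquad\sum_{j\le\delta R}\binom Rj\le p^{\eps R}\quad\text{for all }R\ge1.
\]

Given $R\ge1$ and $\mathbf x=(x_0,\dots,x_k)\in(\Z_p^\times)^{k+1}$, put $\lam_i=p^{v_i}x_i$ and $z_l=p^{-R}x_0\Lam_{n_l-1}$. Call $l$ \emph{active} for $\mathbf x$ if
\[
\max\bigl\{|\psi(z_l)-1|,\ |\psi(\lam_1z_l)-1|\bigr\}\ge p^{-D}.
\]
For fixed $\om$ and $R$, this depends only on $\mathbf x$ modulo $p^R$, and it implies $l\le R$. Let $E_R(\om)$ be the set of classes of $(x_1,\dots,x_k)$ modulo $p^R$ for which some $x_0$ gives at most $\delta R$ active indices.

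\emph{Step 2: inactive indices determine digits.} Say that $l$ \emph{controls} the position $j\in\{0,\dots,R-1\}$ if
\[
R-m_l-D\le j<R-m_l-v_1.
\]
Suppose that $l$ controls $j$, that $l$ is inactive for both $\mathbf x$ and $\mathbf x'$, and that $x_i=x_i'$ for $i\ge2$. We claim that
\begin{equation}\label{eq:digit}
(x_0,x_1)\equiv(x_0',x_1')\bmod p^j\quad\Longrightarrow\quad(x_0,x_1)\equiv(x_0',x_1')\bmod p^{j+1}.
\end{equation}
Write $z_l=p^{m_l-R}a$ and $\lam_1z_l=p^{m_l+v_1-R}b$. Then $a=cx_0x_1^N$ and $b=ax_1$, where $N$ depends only on $\om$ and $l$, and $c$ is a monomial in $x_2,\dots,x_k$. Define $a',b'$ in the same way.

The hypothesis of \eqref{eq:digit} gives $a\equiv a'$ and $b\equiv b'$ modulo $p^j$. So $\psi(z_l-z_l')$ and $\psi(\lam_1z_l-\lam_1'z_l')$ are $p^D$-th roots of unity. Since $l$ is inactive, they lie within $2p^{-D}$ of $1$. Every $p^D$-th root of unity other than $1$ is at distance at least $4p^{-D}$ from $1$, so both equal $1$. Hence $a\equiv a'$ and $b\equiv b'$ modulo $p^{R-m_l-v_1}$, and in particular modulo $p^{j+1}$. As $x_1=b/a$ and $x_0=a/(cx_1^N)$, the claim follows.

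\emph{Step 3: counting.} The index $l$ controls $j$ exactly when $m_l+v_1<R-j\le m_l+D$. So the number of positions controlled by no index is at most
\[
m_1+v_1+\sum_{l\le R}\tau_l\one_{\tau_l>D-v_1}.
\]
Let $\Omega_R$ be the event that this expression is at most $\eps R$. By the law of large numbers, almost every $\om$ lies in $\Omega_R$ for all large $R$.

Let $\om\in\Omega_R$. There are at most $p^{(k-1)R}$ choices for $x_2,\dots,x_k$ modulo $p^R$, and at most $p^{\eps R}$ choices for a set of at most $\delta R$ active indices. Fix these choices. All but $\eps R+D\delta R\le2\eps R$ positions are controlled by an inactive index. By \eqref{eq:digit}, at such a position the $p$-adic digits of $x_0$ and $x_1$ are determined by the lower digits. This leaves at most $p^{4\eps R}$ pairs $(x_0,x_1)$ modulo $p^R$. Therefore
\[
|E_R(\om)|\le p^{(k-1+5\eps)R}\qquad\text{for }\om\in\Omega_R.
\]

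\emph{Step 4: an exceptional set independent of $\om$.} Let $E_R$ be the set of classes $\mathbf c$ such that
\[
\PP\{\om\in\Omega_R:\mathbf c\in E_R(\om)\}\ge R^{-2}.
\]
By Step 3, $|E_R|\le R^2p^{(k-1+5\eps)R}$. Let $E$ consist of those $\lam\in U$ for which the class of $(x_1,\dots,x_k)$ lies in $E_R$ for infinitely many $R$. Then $\dim_HE\le k-1+5\eps$.

Let $\lam\notin E$ and $\Delta\ne0$. By the Borel--Cantelli lemma, for a.e.\ $\om$ and all large $R$, every $x_0$ gives more than $\delta R$ active indices. Given a large $\xi$, write $\xi\Delta=p^{-R}x_0$ with $x_0\in\Z_p^\times$. Applying \eqref{eq:factor} with $\zeta=\xi\Lam_{n_l-1}$ for each active $l$, we obtain
\[
\bigl|\widehat{\eta'^{\om}}(\xi)\bigr|\le\bigl(1-\tfrac14k^{-r-1}p^{-2D}\bigr)^{\delta R}.
\]
Since $p^R=|\xi||\Delta|$, this is power decay.
\end{proof}

\section{Absolute continuity of self-similar measures}

We need the $p$-adic version of \cite[Lemma 2.1]{Sh}.

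\begin{lem}\label{lem:ac}
Let $\rho',\rho''$ be probability measures on $\Z_p$. If $\rho'$ has power decay and $\ldim\rho''\ge1$, then $\rho'*\rho''$ is absolutely continuous.
\end{lem}

\begin{proof}
Suppose that $|\widehat{\rho'}(\xi)|=O(|\xi|^{-\kappa})$. Let $\rho_C$ be the restriction of $\rho''$ to the set of $x$ such that $\rho''(\cD_R(x))\le Cp^{-(1-\kappa)R}$ for all $R\ge0$. Then $\rho_C$ increases to $\rho''$ as $C\to\infty$. By Plancherel's theorem,
\[
\int_{|\xi|\le p^R}|\widehat{\rho_C}(\xi)|^2\,d\xi=p^R\sum_{D\in\cD_R}\rho_C(D)^2\le Cp^{\kappa R}.
\]
So the integral of $|\widehat{\rho'}\,\widehat{\rho_C}|^2$ over $\{|\xi|=p^R\}$ is $O(p^{-\kappa R})$. Summing over $R$, we see that $\rho'*\rho_C$ has an $L^2$ density. Now let $C\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
The exponent $\chi(\mu)$ depends only on the valuations $v_i=v(\lam_i)$. It therefore suffices to treat one set $U$ as in Section 5, with $H(\bw)>\sum_iw_iv_i$. Choose $r$ and $M$ so large that
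\begin{equation}\label{eq:super}
(M-1)\bigl(rH(\bw)-k\log(r+2)\bigr)>M\bigl(r+\tfrac12\bigr)\chi(\mu).
\end{equation}

Let $Z\subset U$ be the set of $\lam$ such that $g_u(0)=g_{u'}(0)$ for two different words of the same length. The difference $g_u(0)-g_{u'}(0)$ is a polynomial in $\lam$. If $u$ and $u'$ first differ at position $j$, its homogeneous part of degree $j-1$ is $(t_{u_j}-t_{u_j'})\lam_{u_1}\cdots\lam_{u_{j-1}}$, so the polynomial is not zero. At each zero of a non-zero polynomial $P$, some derivative of $P$, possibly of order zero, vanishes and has non-zero gradient. By the implicit function theorem, $Z$ is covered by countably many Lipschitz graphs over subsets of $\Q_p^{k-1}$. Hence $\dim_HZ\le k-1$.

Let $\lam\in U\setminus Z$. In particular, $\Delta(\lam)\ne0$. Group the letters of $\om$ into consecutive $M$-tuples. The measures $\eta''^{\om}$ are then generated by a model $\Sigma''$ with alphabet $I^M$, in which the letter $(\om_1,\dots,\om_M)$ has ratio $\Lam_M$ and measure $\eta^\om_{M-1}$.

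Given $\om$, different choices of words in the retained blocks give different finite sums. Otherwise we could fill the omitted blocks with the same words on both sides and conclude that $\lam\in Z$. Thus
\[
h(\Sigma'')=(M-1)\,\E H(\theta_{\om_1})\ge(M-1)\bigl(rH(\bw)-k\log(r+2)\bigr).
\]
Since $\chi(\Sigma'')=M(r+\frac12)\chi(\mu)$, inequality \eqref{eq:super} gives $h(\Sigma'')>\chi(\Sigma'')$. By Theorem \ref{thm:model}, $\ldim\eta''^{\om}\ge1$ for a.e.\ $\om$.

Now fix $\eps>0$ and let $E$ be the set from Proposition \ref{prop:decay}. For $\lam\notin Z\cup E$, Lemma \ref{lem:ac} shows that $\eta^\om=\eta'^{\om}*\eta''^{\om}$ is absolutely continuous for a.e.\ $\om$. By \eqref{eq:dis}, so is $\nu$. The exceptional parameters in $U$ therefore have Hausdorff dimension at most $k-1+5\eps$. As $\eps$ is arbitrary, the theorem is proved.
\end{proof}

\end{document}
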